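\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{A law of large numbers for geodesics in planar first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of edges in a long geodesic of first-passage percolation on $\Z^2$ is asymptotic to a constant times the distance traveled, for almost every outer normal direction of the limit shape. In the same directions, the average along the geodesic of any bounded local function of the weights has a deterministic limit. The proof covers exponential and uniform weights, among others, and assumes nothing about curvature or fluctuation exponents. For these directions it answers a question that goes back to Hammersley and Welsh.
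\end{abstract}

\section{Introduction}

\subsection{Background}
First-passage percolation assigns i.i.d.\ positive weights $(t_e)$, with common law $\mu$, to the nearest-neighbor edges of $\Z^2$. The passage time of a path is $\tau(\gamma)=\sum_{e\in\gamma}t_e$, and
\[
\tau(x,y)=\inf_{\gamma:x\to y}\tau(\gamma).
\]
For continuous $\mu$ the infimum is almost surely attained by a unique path, the geodesic $Geo(x,y)$. See \cite{ADH} for a survey.

By subadditivity, $\tau(0,x)$ is asymptotic to a norm $g(x)$, whose unit ball is the limit shape. No such argument applies to the geodesic itself. The question whether its length $\#Geo(0,x)$ obeys a law of large numbers dates from the first paper on the model, by J.~Hammersley and D.~Welsh \cite{HW}. C.~Hoffman later asked whether the empirical distribution of the weights on the geodesic converges; see \cite{Bates}.

H.~Kesten \cite{Kesten80} showed that the length is of linear order. In their proof of sublinear variance, M.~Damron, J.~Hanson and P.~Sosoe \cite{DHS} bounded the expected number of geodesic edges with weight in a given set, and further estimates of this kind are in \cite{DHJLS}. Results on convergence come from a remark in \cite{HW,SW}: the time constant is a concave function of a shift added to every weight, and its derivative, where it exists, is the limiting length. This gives convergence for all but countably many shifts of a given law. A.~Krishnan, F.~Rassoul-Agha and T.~Sepp\"al\"ainen \cite{KRS} developed this duality, and E.~Bates \cite{Bates} proved convergence of empirical measures for generic laws. These arguments do not decide the question for a specified law such as the exponential, and for some laws with atoms the derivative does not exist \cite{SZ,KRS}. For exponential last-passage percolation, J.~Martin, A.~Sly and L.~Zhang \cite{MSZ} proved convergence of the environment seen from the geodesic by using exact solvability.

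\subsection{Main result}
We assume that $t_e=\Psi(\xi_e)$, where the $\xi_e$ are independent standard Gaussians and
\begin{equation}\label{A}
\Psi:\R\to(0,\infty)\text{ is }C^2,\qquad \Psi'>0,\qquad \sup\Psi''<\infty .
\end{equation}
If $\Phi_0$ is the Gaussian distribution function, then $\Psi=-\log(1-\Phi_0)$ gives the exponential law and satisfies \eqref{A}. So does every law with a positive $C^1$ density on a compact subinterval of $[0,\infty)$.

A \emph{local observable} $f=(f_e)$ is specified by two bounded measurable functions of finitely many weights, one for each orientation of an edge. The number $f_e$ is the value of the appropriate function on the configuration seen from $e$.

\begin{thm}\label{main}
Assume \eqref{A}. For Lebesgue-almost every unit vector $\nu\in\R^2$ the following holds, where $v$ is the point of the limit shape that maximizes $x\cdot\nu$. There is a constant $\lambda\in(0,\infty)$, and for each local observable $f$ a constant $\langle f\rangle$, such that almost surely, for every sequence $(x_n)$ in $\Z^2$ with $x_n/n\to v$,
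\[
\frac{\#Geo(0,x_n)}{n}\to\lambda,\qquad
\frac1{\#Geo(0,x_n)}\sum_{e\in Geo(0,x_n)}f_e\to\langle f\rangle .
\]
\end{thm}

The maximizer $v$ is unique for all but countably many $\nu$. By the shape theorem, the result applies in particular to the geodesics from $0$ to the half-planes $\{x\cdot\nu\ge n\,v\cdot\nu\}$. Taking $f_e=\mathbf 1_{\{t_e\le s\}}$ answers Hoffman's question in these directions.

The directions covered can be described explicitly. For a slope $\beta\in\R$ and $\theta>0$ put
\[
\Delta(\theta)=g(1,\beta+\theta)+g(1,\beta-\theta)-2g(1,\beta).
\]
\begin{df}
The slope $\beta$ is \emph{regular} if $\Delta(\theta)\ge\theta^3$ for all small $\theta$ and, for every $L\ge1$,
\begin{equation}\label{reg}
\liminf_{J\to\infty}\frac1J\sum_{j=1}^J\frac{\Delta(L2^{-j})}{\Delta(2^{-j-1})}<\infty .
\end{equation}
\end{df}
Lemma~\ref{ae} shows that, for every norm, almost every normal corresponds to a regular slope. Given a local observable $\phi$ with $|\phi|\le1$, and $|b|\le1/2$, let $\tau_b$ be the passage time for the weights $t_e(1+b\phi_e)$. Let $m(b)$ be its time constant at $(1,\beta)$. The function $m$ is concave. We deduce Theorem~\ref{main} from the following result.

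\begin{thm}\label{diff}
Assume \eqref{A} and let $\beta$ be regular. For every $\phi$, the function $m$ is differentiable at $0$.
\end{thm}

\begin{remark}
For exponential weights, the manuscript \cite{OAI} proves that the limit shape is strictly convex with $C^1$ boundary. Given this, every arc contains uncountably many of the directions in Theorem~\ref{main}. Our proofs do not use \cite{OAI}.
\end{remark}

\begin{remark}
We do not obtain every direction. Any direction of positive and finite curvature is regular, but we cannot show that a prescribed direction, such as a coordinate axis, is regular. We also do not treat dimensions $d\ge3$.
\end{remark}

The method combines several known ideas. Lemma~\ref{convex} is a variant of a Gaussian convexity result of W.-K.~Chen \cite{Chen}; see also \cite{PV}. Cutting a geodesic into pieces that can be reassembled in halves is due to D.~Burago \cite{Burago}. W.~Cooperman \cite{Coop} used it in a random medium, in place of K.~Alexander's convex hull argument \cite{Al97}. Multi-scale estimates in boxes adapted to the fluctuations appear in \cite{Al20,BSS}, under curvature hypotheses or rotation invariance. Lemma~\ref{WA} follows Wehr--Aizenman \cite{WA} and Newman--Piza \cite{NP}. Forcing a geodesic through a prescribed local configuration is the method of J.~van den Berg and H.~Kesten \cite{BK93}. Here it is done on arbitrarily large scales at a bounded cost in probability, as was done for solvable models in \cite{BaSaSl}.

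\subsection{Outline of the paper}
Section~\ref{s2} derives two inequalities for passage times from a representation of Gaussian entropy. Section~\ref{s3} estimates passage times in coordinates adapted to a given scale. In Section~\ref{s4} we select a sequence of scales on which these estimates are sharp up to constants. Section~\ref{s5} shows that on these scales large gains, and coalescence, have probability bounded below. The two theorems are proved in Section~\ref{s6}.

\subsection{Notation and preliminary results}
From Section~\ref{s3} on, a regular slope $\beta$ is fixed. Constants $c,C>0$ depend only on $\mu$ and $\beta$, and may change from line to line. An edge belongs to a region if both its endpoints do. We use the following results.

\medskip\noindent\textbf{Shape theorem} \cite{CD,Boivin}. For each $|b|\le1/2$ there is a norm such that $\tau_b(0,x)$ equals that norm of $x$ up to $o(|x|)$, almost surely and in $L^1$. Also $\E\tau(0,x)\ge g(x)$.

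\medskip\noindent\textbf{Harris's inequality.} Decreasing functions of independent variables are positively correlated. By Strassen's theorem it follows that, for a decreasing event $A$ of positive probability, there is a coupling $\omega'\le\omega$ in which $\omega$ has law $\Pp$ and $\omega'$ has law $\Pp(\cdot\mid A)$.

\medskip\noindent\textbf{The BK inequality} \cite{BK85}, \cite[Section~4]{Kesten86}. Let $\mathcal P_1,\dots,\mathcal P_J$ be families of paths. Give each path a cost equal to its passage time plus a deterministic number. The least total cost of edge-disjoint paths $\gamma_i\in\mathcal P_i$ stochastically dominates the sum of independent copies of the $J$ separate least costs. Also, a decreasing event $A$ occurs twice disjointly with probability at most $\Pp(A)^2$.

\medskip\noindent\textbf{Lattice animals} \cite{Martin}. Let $(X_z)_{z\in\Z^2}$ be indicators of mean at most $p$. Suppose that any subfamily whose indices are at mutual distance more than $W\ge1$ is independent. Then
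\begin{equation}\label{animal}
\E\max\Big\{\sum_{z\in A}X_z:\ 0\in A,\ A\text{ connected},\ \#A\le J\Big\}\le CW^2Jp^{1/2}.
\end{equation}
The independent case is in \cite{Martin}; in general, split $\Z^2$ into $CW^2$ classes.

\medskip\noindent\textbf{Chords} \cite{HR}. If $\gamma:[0,1]\to\R^2$ is piecewise linear, there are $s\le s'$ with $\gamma(s')-\gamma(s)=\frac12(\gamma(1)-\gamma(0))$. This is the Hobby--Rice theorem for two functions.

\subsection{Proof sketch}
\noindent\textbf{The setup.} If $m$ has a corner at $0$, there are two kinds of nearly optimal path with different averages of $t_e\phi_e$. For small $b>0$ the $\tau_b$-geodesic is almost entirely of the first kind, and for small $b<0$ it is almost entirely of the second. We show that neither can be so pure.

\medskip\noindent\textbf{Step 1.} We measure fluctuations at distance $n$ by the lower exponential moments of $\tau$. Along a sequence of scales, a single number $r$ then controls the lower tail, the upper tail and the error in the mean, with no logarithmic loss. Regularity of $\beta$ gives polynomial growth of $r$. It also lets us choose scales on which a geodesic has room to move sideways at cost $O(r)$.

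\medskip\noindent\textbf{Step 2.} On these scales a fixed region contains a path that saves time $sr$ with probability at least $e^{-Cs^2}$. By the BK inequality, for a suitable $s$ all such paths are likely to intersect. Two such regions in a row force all passing geodesics to share a segment. With probability bounded below, this segment is of the wrong kind for one of the two signs of $b$.

\medskip\noindent\textbf{Step 3.} We plant that configuration next to a long $\tau_b$-geodesic, with two still larger gains at its ends to attract the geodesic. The cost in probability does not depend on the scale. So a fixed fraction of the geodesic is of the wrong kind, which is a contradiction.

\section{Entropy and exponential moments}\label{s2}
We use F\"ollmer's representation of the entropy $H(\cdot)$ relative to standard Gaussian measure on $\R^N$; see \cite{Lehec}. Let $B$ be a Brownian motion, $u$ an adapted drift and $U=\int_0^1u_s\,ds$. Then the law of $B_1+U$ has entropy at most $\frac12\E\int_0^1|u_s|^2ds$. Conversely, every law of finite entropy arises in this way with equality.

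Let $X(\xi)$ be the passage time between two points, using only a given finite set of edges that connects them. Put $\Theta=\max(1,\sup\Psi'')$. The function $X(\xi)-\Theta|\xi|^2/2$ is a minimum of concave functions. Hence, for $\lambda\notin(0,1)$,
\begin{equation}\label{semi}
X(\xi+\lambda U)\le(1-\lambda)X(\xi)+\lambda X(\xi+U)+\tfrac12\Theta(\lambda^2-\lambda)|U|^2 .
\end{equation}
Put $k_0=1/(4\Theta)$. Since $\Psi(x)\le C+\Theta x^2$, we have $\E e^{k_0t_e}<\infty$.

\begin{lma}\label{convex}
Let $\psi(k)=\log\E e^{-k(X-\E X)}$. If $0<k'\le k_0$ and $-k_0\le k\le k'/2$, then
\[
\psi(k)\le2(k/k')^2\psi(k').
\]
The same holds with $X=\tau(0,y)$.
\end{lma}
\begin{proof}
Let $k\neq0$. Take the drift representing the law with density proportional to $e^{-kX}$. Let $H$ be the entropy of that law and $D=\E X(B_1+U)-\E X$, so that $\psi(k)=-kD-H$. Put $\lambda=k'/(2k)$. Then $\lambda\notin(0,1)$ and $\Theta k'(\lambda^2-\lambda)\le\lambda^2$. Apply the variational formula for $\psi(k')$ to the law of $B_1+\lambda U$. By \eqref{semi} and $\E|U|^2\le2H$,
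\[
\psi(k')\ge-k'\lambda D-\Theta k'(\lambda^2-\lambda)H-\lambda^2H\ge2\lambda^2(-kD-H).
\]
For $\tau(0,y)$, let the edge set increase to the whole lattice and use dominated convergence.
\end{proof}

\begin{lma}\label{extra}
Suppose $\Pp(X\le s)\ge p$ and $\Pp(X\ge s+h)\ge p$, with $h,p>0$. There is $C_p$, depending only on $p$ and $\Theta$, such that for $\lambda\ge1$,
\[
\Pp\big(X\le s-(\lambda-1)h+C_p\lambda^2\big)\ge e^{-C_p\lambda^2}.
\]
\end{lma}
\begin{proof}
Take the drift representing $\Pp(\cdot\mid X\le s)$, whose entropy is $H\le\log(1/p)$. With probability at least $p/2$, both $X(B_1)\ge s+h$ and $|U|^2\le4H/p$. In that case \eqref{semi} puts $B_1+\lambda U$ in the event $A$ of the statement. The law of $B_1+\lambda U$ has entropy at most $\lambda^2H$. The entropy inequality therefore gives $(p/2)\log(1/\Pp(A))\le\lambda^2H+\log2$.
\end{proof}

For $k>0$ and $y\in\Z^2$ define
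\[
F_k(y)=-k^{-1}\log\E e^{-k\tau(0,y)},\qquad g_k(y)=\lim_{N\to\infty}F_k(Ny)/N .
\]
By Harris's inequality $F_k$ is subadditive. So $g_k\le F_k$, and $g_k$ extends to a seminorm on $\R^2$. It is nonincreasing in $k$ and at most $g$. Since $\psi(k)=k(\E\tau-F_k)$, Lemma~\ref{convex} gives, for $0<2k\le k'\le k_0$,
\begin{equation}\label{cv}
\E\tau(0,y)-F_k(y)\le\frac{2k}{k'}\big(\E\tau(0,y)-F_{k'}(y)\big),\qquad g-g_k\le\frac{2k}{k'}(g-g_{k'}).
\end{equation}

\section{Passage times in a frame}\label{s3}
Write $y^\perp=y_2-\beta y_1$, $G(s)=g(1,\beta+s)$, and
\[
\varepsilon(k)=g(1,\beta)-g_k(1,\beta).
\]
By \eqref{cv}, $\varepsilon(k)\le Ck$. The function $\Delta$ is convex and strictly increasing, with $\Delta(\theta)\le C\theta$. Let $\theta(\cdot)$ denote its inverse, which is concave and tends to $0$ at $0$.

\subsection{Frames}
Fix a small constant $\rho_*$ and a large constant $a_*$. A \emph{frame} is a triple $(n,r,a)$, with $n$ an integer, such that
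\[
a_*\le a\le r\le\rho_*n,\qquad \varepsilon(1/a)\le a/n .
\]
To a frame we attach
\[
\rho=\frac rn,\qquad\theta=\theta(\rho),\qquad w=n\theta,\qquad p=\frac{G(\theta)-G(-\theta)}{2\theta},
\]
\[
\ell(y)=(G(0)-2\rho)y_1+py^\perp,\qquad\|y\|=\frac{|y_1|}n+\frac{|y^\perp|}w,\qquad B(W)=\{y:\|y\|\le W\}.
\]
For a path $\gamma$ from $y$ to $y'$, put $S(\gamma)=\tau(\gamma)-\ell(y'-y)$. Similarly put $S(y,y')=\tau(y,y')-\ell(y'-y)$.

We have $|p|\le C$, and $w\ge cr$ is large. As a function of $(n,r)$, $w$ is homogeneous of degree one and nondecreasing in each variable. If two frames have $\theta'\le\theta$, both $p$ and $p'$ lie between $(G(0)-G(-\theta))/\theta$ and $(G(\theta)-G(0))/\theta$. So any two frames satisfy
\begin{equation}\label{pp}
|p-p'|\le r/w+r'/w'.
\end{equation}

\begin{lma}\label{frame}
In any frame, for $0<k\le1/(16a)$,
\begin{align}
g_k(y)-\ell(y)&\ge r\|y\|/8&&\text{for all }y,\label{low}\\
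g(y)-\ell(y)&\le3ry_1/n&&\text{if }|y^\perp|/w\le y_1/n.\label{up}
\end{align}
\end{lma}
\begin{proof}
The convex function $h(s)=G(s)-G(0)-ps$ has $h(0)=0$ and $h(\pm\theta)=\rho/2$. This gives \eqref{up}, and also $h(s)\ge\rho|s|/(2\theta)-\rho$ for all $s$. Define $h_k$ in the same way, with $g_k(1,\beta+s)$ in place of $G(s)$. Then $h_{1/a}(0)\ge-\rho$ and $h_{1/a}(\pm\theta)\le\rho/2$. By convexity, $h_{1/a}(s)\ge-\rho-3\rho|s|/(2\theta)$. Now \eqref{cv} gives
\[
h_k(s)\ge\tfrac78h(s)+\tfrac18h_{1/a}(s)\ge\rho|s|/(4\theta)-\rho .
\]
By homogeneity and continuity, \eqref{low} follows for $y_1\ge0$.

For $y_1<0$, let $E=g_k(y)-G(0)y_1-py^\perp$. The triangle inequality and the case $y_1=0$ give $E\ge r|y^\perp|/(4w)$. Since $g_k\ge0$, also $E\ge G(0)|y_1|-C|y^\perp|$. Together these give $E\ge c\min(1,\rho/\theta)|y_1|$, which is at least $6\rho|y_1|$ when $\rho_*$ is small. Thus $g_k(y)-\ell(y)=E-2\rho|y_1|\ge E/2+\rho|y_1|$.
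\end{proof}

Let $\mathcal K=\{y\in\Z^2:n\le y_1\le4n,\ |y^\perp|\le w/2\}$ and $M=\max_{y\in\mathcal K}S(0,y)$.
\begin{df}
The frame is \emph{good} if $\E e^{M/a}\le e^{3000r/a}$.
\end{df}
For large $n$, the triple $(n,\rho_*n,n^{2/3})$ is a good frame. Indeed, for $y\in\mathcal K$ we have $\E S(0,y)\le13r$ by \eqref{up} and the shape theorem. Also $\psi(-1/a)\le Cn/a^2$ by Lemma~\ref{convex} with $k'=k_0$. It remains to sum over the $O(n^2)$ points of $\mathcal K$.

\subsection{Estimates in a good frame}
A \emph{cell} is a set $\{jn\le y_1<(j+1)n,\ iw/4\le y^\perp<(i+1)w/4\}$ with $i,j\in\Z$. For cells $Q,Q'$ let $S(Q,Q')$ be the minimum of $S(y,y')$ over $y\in Q$, $y'\in Q'$. Put $Z(y)=\E e^{-kS(0,y)}$, so that $Z(y)\le e^{-kr\|y\|/8}$ for $k\le1/(16a)$.

Choose lattice points $q^\pm(Q)$ with $Q-q^-(Q)\subset\mathcal K$ and $q^+(Q)-Q\subset\mathcal K$. Put $d(Q,Q')=q^+(Q')-q^-(Q)$. Then $S(q^-(Q),q^+(Q'))$ is at most $S(Q,Q')$ plus two copies of $M$, and all three terms increase with the weights. In a good frame $\E M\le Cr$, so Harris's and Jensen's inequalities give
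\begin{equation}\label{cell}
\E e^{-kS(Q,Q')}\le e^{Ckr}Z(d(Q,Q')).
\end{equation}
The vector $d(Q,Q')$ is within $\|\cdot\|$-distance $C$ of every vector in $Q'-Q$.

Call $(y,y')$ a \emph{forward pair} if $z=y'-y$ satisfies $z_1\ge20n$ and $|z^\perp|/w\le z_1/(20n)$. Let $\mathcal L_W$ be the event that every path $\gamma$ in $B(W)$, with endpoints $y,y'$ say, has
\[
S(\gamma)\ge r\|y'-y\|/16-r\sqrt W .
\]

\begin{lma}\label{est}
In a good frame the following hold, for $W\ge C$.
\begin{enumerate}[(1)]
\item The probability that some forward pair in $B(W)$ has $S(y,y')>sr$ is at most $CW^2e^{-s/(CW)}$.
\item $\Pp(\mathcal L_W^c)\le Ce^{-c\sqrt W}$. Suppose $W$ is dyadic and $\mathcal L_{W'}$ holds for all dyadic $W'\ge W$. Then every path with both ends in $B(W/4)$ has $S\ge-r\sqrt W$. If the path leaves $B(W)$, then $S\ge rW/16$.
\item There is a constant $\mathbf C_1$ such that the following has probability tending to $1$ as $N\to\infty$. Let $\gamma$ be any self-avoiding path from $0$ to the line $\{y_1=N\}$ with $S(\gamma)\le3\rho N$. Let $z_j$ be its first vertex on $\{y_1=jn\}$, for $0\le j\le N/n$. Then $\gamma$ meets at most $\mathbf C_1N/n$ cells, and
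\[
\sum_j|z_{j+1}^\perp-z_j^\perp|\le\mathbf C_1wN/n .
\]
\end{enumerate}
\end{lma}
\begin{proof}
Take $k=1/(16a)$, so that $kr\ge1/16$.

(1) Use as a grid the lattice points nearest to $\{y_1\in n\Z,\ y^\perp\in(w/8)\Z\}$. A forward pair can be joined through grid points near the segment between them, by at most $CW$ steps, each in $\mathcal K$. Every step has a grid point as one endpoint, so its $S$ is bounded by one of $CW^2$ copies of $M$. Goodness gives $\Pp(M>sr)\le Ce^{-s}$.

(2) By \eqref{cell} and Markov's inequality, a given pair of cells violates $\mathcal L_W$ with probability at most $e^{kr(C-\sqrt W)}$. There are $CW^4$ pairs. For the second claim, suppose the path leaves $B(W)$ and let $W'$ be the least dyadic number for which $B(W')$ contains it. Split the path at a vertex of norm greater than $W'/2$ and apply $\mathcal L_{W'}$ to both parts.

(3) Cut $\gamma$ each time it first reaches distance $L_0$ from the previous cut. Suppose there are $J$ full pieces, followed by a shorter one. Sum over the cells of the cut points and use the BK inequality and \eqref{cell}. The probability that such a path exists is at most
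\[
(CL_0^2)^{J+1}\exp\big(kr(3N/n+C(J+1)-L_0J/8)\big).
\]
For a large constant $L_0$, the sum of this over $J\ge4N/n$ tends to $0$. So $\gamma$ consists of at most $5N/n$ pieces of diameter at most $3L_0$, which gives both claims.
\end{proof}

\subsection{Approximating $F_k$ by $g_k$}
\begin{lma}\label{halve}
In a good frame there is $q\in\Z^2$, with $0<q_1\le Cn$ and $|q^\perp|\le1$, such that for all $0<k\le1/(16a)$ and $y\in\Z^2$,
\[
F_k(y+2q)\le g_k(y)+2\ell(q)+Cr+\frac Ck\log K,\qquad K=100+\frac{g(y)-\ell(y)}r+\frac1{kr}.
\]
\end{lma}
\begin{proof}
Let $q_1$ be a large constant multiple of $n$. Put $y^{(j)}=2^jy+2q$ and $\Phi_j=F_k(y^{(j)})-\ell(y^{(j)})\ge0$. Note that $y^{(j+1)}=2(y^{(j)}-q)$.

By the chord theorem, the geodesic from $0$ to $y^{(j+1)}$ splits into three pieces, the middle one having displacement $y^{(j)}-q+O(1)$. Sum over the cells containing the two cut points. The first cell determines the second up to $C$ choices. By the BK inequality and \eqref{cell},
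\[
e^{-k\Phi_{j+1}}\le e^{Ckr}\sum Z(d_1)Z(d_2)Z(d_3),
\]
where $d_2$ and $d_1+d_3$ are both within distance $C$ of $y^{(j)}-q$. If $q_1/n$ is large enough, every lattice vector within distance $C$ of $q$ is a sum of boundedly many vectors of $\mathcal K$. Since $Z$ is supermultiplicative, $Z(d_2)$ and $Z(d_1)Z(d_3)$ are therefore each at most $e^{Ckr}e^{-k\Phi_j}$.

Each term of the sum is also at most $e^{-kr\|d_1\|/8}$. Put $R=C(2+\Phi_{j+1}/r+1/(kr))^2$. The terms with $\|d_1\|>R$ contribute at most $\frac12e^{-k\Phi_{j+1}}$ to the right side, and there are at most $CR^2$ other terms. Hence
\begin{equation}\label{step}
\Phi_j\le\tfrac12\Phi_{j+1}+Cr+\frac Ck\log\Big(2+\frac{\Phi_{j+1}}r+\frac1{kr}\Big).
\end{equation}

Put $I=g_k(y)-\ell(y)+r\le Kr$ and $E=r+k^{-1}\log K\le K^2r$. We claim that $\Phi_j\le2^jI+A(E+j/k)$ for a large constant $A$. This holds for large $j$, by the definition of $g_k$. If it holds at $j+1$, the logarithm in \eqref{step} is at most $C(j+\log K+\log A)$. As $1/k\le E/4$,
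\[
\Phi_j\le2^jI+\tfrac58A(E+j/k)+C(1+\log A)(E+j/k).
\]
For large $A$ this is the claim at $j$. The case $j=0$ proves the lemma.
\end{proof}

\subsection{From one frame to the next}
\begin{prop}\label{rec}
There is a constant $\mathbf C_2$ with the following property. Let $(n',r',a')$ be a good frame, and let $(n,r,a)$ be a frame with
\[
n\ge\mathbf C_2n',\qquad a\ge2a',\qquad r\ge\mathbf C_2r',\qquad r\ge\mathbf C_2\,a\log\frac{nr}{n'r'} .
\]
Then $(n,r,a)$ is good.
\end{prop}
\begin{proof}
Primes refer to the first frame. Put $T=nr/(n'r')$, so that $\mathbf C_2\le w/w'\le T$. Choose a set $\mathcal N\subset\mathcal K-\mathcal K'$ of at most $CT^2$ points with $\mathcal K\subset\mathcal N+\mathcal K'$.

Let $z\in\mathcal N$ and $y=z-2q'$. For large $\mathbf C_2$, \eqref{up} applies to $y$ and gives $g(y)-\ell(y)\le12r$. By \eqref{pp}, $g(y)-\ell'(y)\le CTr'$. Apply Lemma~\ref{halve} in the first frame, with $k=1/(64a)$:
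\[
F_k(z)\le\ell(z)+12r+Cr/\mathbf C_2+Cr'+Ca\log T\le\ell(z)+13r .
\]
By \eqref{low}, $F_{4k}(z)\ge\ell(z)$. Then \eqref{cv} gives $\E\tau(0,z)\le2F_k(z)-F_{4k}(z)\le\ell(z)+26r$. It follows that $\psi(4k)\le2r/a$, and Lemma~\ref{convex} gives $\psi(-2/a)\le4096r/a$. Thus
\[
\E e^{2S(0,z)/a}\le e^{4148r/a}.
\]
By \eqref{pp}, $\ell'-\ell\le r$ on $\mathcal K'$. So
\[
M\le r+\max_{z\in\mathcal N}S(0,z)+\max_{z\in\mathcal N}M'_z,
\]
where $M'_z$ is the translate of $M'$ by $z$. Since $a\ge2a'$, Jensen's inequality gives $\E e^{2M'/a}\le e^{6000r'/a}$. By Cauchy--Schwarz,
\[
\E e^{M/a}\le CT^2\exp\big((2075r+3000r')/a\big),
\]
which is at most $e^{3000r/a}$ if $\mathbf C_2$ is large.
\end{proof}

\section{The choice of scales}\label{s4}

\subsection{Regular slopes}
\begin{lma}\label{ae}
For almost every unit vector $\nu$, the maximizer $v$ in Theorem~\ref{main} is, up to a lattice symmetry, a positive multiple of $(1,\beta)$ with $\beta$ regular.
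\end{lma}
\begin{proof}
Let $\kappa$ be the second derivative, as a measure, of the convex function $H(\beta)=g(1,\beta)$. Write $\kappa_\beta(\theta)=\kappa[\beta-\theta,\beta+\theta]$. Then
\[
\tfrac12\theta\,\kappa_\beta(\theta/2)\le\Delta(\theta)\le\theta\,\kappa_\beta(\theta).
\]
Fix a compact interval $I$ and divide it into intervals of length $\theta$. Summing over these intervals gives
\[
\kappa\{\beta\in I:\kappa_\beta(\theta)\le\theta^{3/2}\}\le C_I\theta^{1/2},\qquad
\int_I\frac{\kappa_\beta(4L\theta)}{\kappa_\beta(\theta)}\,\kappa(d\beta)\le C_{I,L}.
\]
Apply the Borel--Cantelli lemma to the first bound, along dyadic $\theta$, and Fatou's lemma to the second. They show that $\kappa$-almost every $\beta$ is regular.

Consequently, the subgradients $p$ of $H$ at irregular slopes form a Lebesgue-null set. The normal corresponding to $p$ is parallel to $(-H^*(p),p)$, where $H^*$ is the Legendre transform. Its direction is a locally Lipschitz function of $p$ in the interior of the domain of $H^*$. So these normals also form a null set.
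\end{proof}

\subsection{A lower bound on fluctuations}
\begin{lma}\label{WA}
For all large $a$, $\varepsilon(1/a)>a^{-7}$.
\end{lma}
\begin{proof}
Otherwise $(n,r,a)$ is a frame, with $n=\lfloor a^8\rfloor$ and $r=a\log^2a$. It is good by Proposition~\ref{rec}, applied with one fixed good frame. Take $y$ with $y_1=20n$ and $|y^\perp|\le1$. By Lemma~\ref{est} and a Peierls bound, the following has probability at least $1/2$: $S(0,y)\le Cr$, the geodesic stays in $B(C)$, and at least $n$ of its edges have $|\xi_e|\le C$.

Subtract $(nw)^{-1/2}$ from $\xi_e$ for all edges in $B(C)$. This is a shift of bounded Euclidean norm, so the image of the event has probability at least $c$. On the image, $S(0,y)\le Cr-c\sqrt{n/w}$. But \eqref{low} gives $\Pp(S(0,y)\le-s)\le e^{-s/(16a)}$. Hence $\sqrt{n/w}\le Cr$, that is, $\theta\ge cr^{-2}$. Regularity gives $\theta^3\le r/n$. So $n\le Cr^7$, which is false for large $a$.
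\end{proof}

\subsection{Selected frames}
\begin{prop}\label{select}
There are constants $K$ and $\Lambda\ge32$, and an infinite sequence of pairs of good frames $(n,\bar r,a)$ and $(n,r,a)$, with widths $\bar w$ and $w$, such that $a\to\infty$, $r/n\to0$ and
\[
\bar r\le r\le Ka,\qquad w\ge800\,\mathbf C_1\bar w,\qquad\varepsilon\Big(\frac1{\Lambda a}\Big)\ge\frac a{Kn}.
\]
\end{prop}
\begin{proof}
Take $\Lambda$ large, and then a good frame $(n_0,r_0,a_0)=(n_0,\rho_*n_0,n_0^{2/3})$ with $n_0$ large. For $i\ge1$ put
\[
a_i=\Lambda^ia_0,\qquad n_i=\Big\lfloor\frac{a_i}{\varepsilon(1/a_i)}\Big\rfloor,\qquad r_i=2\mathbf C_2\Big(r_{i-1}+a_i\log\frac{n_i}{n_{i-1}}\Big).
\]
By Lemma~\ref{WA} and monotonicity of $\varepsilon$, all $n_i$ are finite, and $n_i\le a_i^8$ for large $i$. By \eqref{cv}, and by $\varepsilon(k)\le Ck$ when $i=1$, we have $n_i/n_{i-1}\ge\Lambda^2/4$. As $a_i\le\Lambda r_{i-1}$, the numbers $\rho_i=r_i/n_i$ satisfy $\rho_i\le\rho_{i-1}/2$ when $\Lambda$ is large. Proposition~\ref{rec} now shows that every $(n_i,r_i,a_i)$ is a good frame. It shows the same for $(n_i,K'r_i,a_i)$, for any fixed $K'\ge1$ and all large $i$.

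The ratios $u_i=r_i/a_i$ satisfy $u_i\le u_{i-1}/2+2\mathbf C_2\log(n_i/n_{i-1})$. Therefore
\[
\sum_{i\le N}u_i\le C+C\log n_N\le CN .
\]
So there is a constant $u$ such that, for all large $N$, at least $3N/4$ indices $i\le N$ have $u_i,u_{i+1}\le u$. For these indices $n_{i+1}\le e^un_i$, and hence $\varepsilon(1/a_{i+1})\ge ca_i/n_i$.

Put $L=800\,\mathbf C_1$, and call $i$ \emph{flat} if $\theta(K'\rho_i)<L\theta(\rho_i)$. Let $D_j$ be the $j$th ratio in \eqref{reg}. If $i$ is flat and $2^{-j-1}<\theta(\rho_i)\le2^{-j}$, then $D_j>K'$. Since $\rho_i\le\rho_{i-1}/2$, each $j$ arises from at most $1+\log_2D_j$ indices $i$. Since $\theta(\rho_i)\ge c\rho_i\ge ca_i^{-7}$, only $j\le CN$ arise from $i\le N$. The number of flat indices $i\le N$ is therefore at most
\[
C+C\,\frac{\log K'}{K'}\sum_{j\le CN}D_j .
\]
By \eqref{reg}, we can fix $K'$ so that this is at most $N/4$ for infinitely many $N$. Thus infinitely many $i$ are not flat and have $u_i,u_{i+1}\le u$. For these take $n=n_i$, $a=a_i$, $\bar r=r_i$ and $r=K'r_i$.
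\end{proof}

From now on, $\ell$, $S$, $B(W)$ and cells refer to the second, wider, frame of such a pair. We call it a \emph{selected} frame. Along the sequence, $w\to\infty$, $w/n\to0$ and $r/n\to0$.

\section{Gains and coalescence}\label{s5}

\begin{lma}\label{gain}
There are constants $W_0$ and $C$ such that, for each $s\ge1$ and all sufficiently late selected frames,
\[
\Pp\big(\text{some path in }B(W_0)\text{ has }S\le-sr\big)\ge e^{-Cs^2}.
\]
\end{lma}
\begin{proof}
Put $k=1/(\Lambda a)$. Take $y$ with $y_1=Ln$ and $|y^\perp|\le1$, and let $z=y+2q$. Lemma~\ref{halve} and Proposition~\ref{select} give
\[
F_k(z)\le g(z)-La/K+Ca\log L .
\]
Fix the integer $L\ge20$ so large that the right side is at most $g(z)-3/k$. Then $\E e^{-k(\tau(0,z)-g(z))}\ge e^3$. By \eqref{low} and \eqref{up}, $\E e^{-2k(\tau(0,z)-g(z))}\le C$. The Paley--Zygmund inequality gives $\Pp(\tau(0,z)\le g(z)-2/k)\ge c$.

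Let $X$ be the passage time from $0$ to $z$ within $B(W_0)$. By Lemma~\ref{est}(2), for a large constant $W_0$ we still have $\Pp(X\le g(z)-2/k)\ge c$. On the other hand, $\E\tau(0,z)\ge g(z)$, and Lemma~\ref{est}(1) gives $\E(\tau(0,z)-g(z))_+^2\le Cr^2\le C/k^2$. By Cauchy--Schwarz,
\[
\Pp(X\ge g(z)-1/k)\ge\Pp(\tau(0,z)\ge g(z)-1/k)\ge c .
\]
Apply Lemma~\ref{extra} with $h=1/k\ge cr$ and $\lambda=Cs$. Its error term $C_p\lambda^2$ is at most $r$ in late frames, and $g(z)-\ell(z)\le Cr$.
\end{proof}

Let $D=100W_0$, where we may take $W_0$ to be a positive integer. Let $V_1,Y_1,Y_2,V_2$ be the translates of $B(W_0)$ by lattice points with $|y^\perp|\le1$ and with $y_1=-2Dn,\,-Dn,\,Dn,\,2Dn$ respectively. A point of one of these four regions and a point of a later one form a forward pair.

\begin{prop}\label{coal}
There is $\mathbf c_1>0$ such that, in all sufficiently late selected frames, the following has probability at least $\mathbf c_1$: there is a path from $Y_1$ to $Y_2$ that is contained in $Geo(y,y')$ for all $y\in V_1$ and $y'\in V_2$.
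\end{prop}
\begin{proof}
By Lemma~\ref{est}, there is a constant $A\ge1$ such that the following event $\mathcal T$ has probability at least $1-10^{-4}$: all forward pairs in $B(3D)$ have $S\le Ar$, and all paths with both ends in $B(3D)$ have $S\ge-Ar$. Let $\eta$ denote the weights outside $Y_1\cup Y_2$. With probability at least $0.99$ we have $\Pp(\mathcal T\mid\eta)\ge0.99$. Fix such an $\eta$.

An \emph{$s$-path for $Y_1$} is a path with both ends in $Y_1$, with no edge in $Y_2$, and with $S\le-sr$. Given $\eta$, the existence of such a path is a decreasing event of the weights in $Y_1$. Let $P(s)$ be its conditional probability, and put $s_j=2A+4Aj$. Then $P(s_0)\le0.01$, and $P(s_j)\ge e^{-Cs_j^2}$ by Lemma~\ref{gain}. If $P(s_{j+1})<10P(s_j)^2$ for all $j<j_0$, then $P(s_{j_0})\le10^{-2^{j_0}}$. This is impossible for a large constant $j_0$. So there is $s=s_{j+1}\le s_{j_0}$ with
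\[
P(s-4A)^2\le P(s)/10 .
\]
Condition the weights in $Y_1$ on the existence of an $s$-path. By the BK inequality, with probability at least $0.9$ there are no two edge-disjoint $(s-4A)$-paths for $Y_1$. Do the same, independently, in $Y_2$, with the roles of the two regions exchanged.

Call the resulting configuration $\omega'$. Couple it to the unconditioned configuration $\omega$ so that $\omega'\le\omega$, with equality outside $Y_1\cup Y_2$. With conditional probability at least $0.79$, $\omega\in\mathcal T$ and both statements on disjoint paths hold for $\omega'$. We work on this event.

Let $\gamma$ be the $\omega'$-geodesic from $y\in V_1$ to $y'\in V_2$. Let $z$ be its first vertex in $Y_2$, or $y'$ if there is none. One can go from $y$ to $z$ by way of the $s$-path for $Y_1$. So the part of $\gamma$ up to $z$ has $S\le(2A-s)r<-Ar$, and it must use $Y_1$. Remove from this part the portions before its first visit and after its last visit to $Y_1$. These portions have unchanged weights, so each has $S\ge-Ar$. What remains is an $(s-4A)$-path for $Y_1$, lying before the first visit of $\gamma$ to $Y_2$. By symmetry, $\gamma$ contains a corresponding path for $Y_2$, which comes later.

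Fix one such geodesic $\gamma_0$. Every other one meets $\gamma_0$ on each of these two subpaths of $\gamma_0$. By uniqueness of geodesics, it contains the part of $\gamma_0$ between the two subpaths. So $\omega'$ lies in the event of the proposition. For the $\eta$ considered, the conditional law of $\omega'$ has density at most $e^{2Cs_{j_0}^2}$ with respect to that of $\omega$. The result follows.
\end{proof}

\section{The law of large numbers}\label{s6}
To prove Theorem~\ref{diff}, suppose that $\delta=m'(0-)-m'(0+)>0$. By concavity,
\begin{equation}\label{kink}
m(b)+m(-b)\le2m(0)-b\delta\qquad(0<b\le1/2).
\end{equation}
The parameters are chosen in the following order. First come constants $W_1$, $L$ and $W_2$, which depend only on $\mu$ and $\beta$. Then we take $b_1>0$ small, then a late selected frame, then $\zeta>0$, and then $b>0$ small. Finally $N\to\infty$.

\subsection{The planted event}
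Let $W_1\ge12D$ be a large dyadic constant, and put $\mathcal R=B(2W_1)$. For each sign, let $\mathcal J^\pm$ be the event that there are paths $\sigma$ and $\sigma'$ in $B(W_1)\cap\{-n\le y_1\le2n\}$, with the same endpoints, such that:
\begin{enumerate}[(a)]
\item for all $y\in V_1$ and $y'\in V_2$, the fastest path from $y$ to $y'$ within $B(W_1)$ has $S\le r\sqrt{W_1}$;
\item every self-avoiding path from $y$ to $y'$ within $B(W_1)$ whose passage time is within $\zeta$ of that fastest one contains $\sigma$;
\item $\tau_{\pm b_1}(\sigma')\le\tau_{\pm b_1}(\sigma)-b_1\delta n/4$.
\end{enumerate}
In late frames these events depend only on the weights in $\mathcal R$.

\begin{lma}\label{plant}
For every large enough $W_1$, every $b_1$, and all sufficiently late selected frames, there is $\zeta\in(0,r)$ such that one of $\mathcal J^+,\mathcal J^-$ has probability at least $\mathbf c_1/4$.
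\end{lma}
\begin{proof}
By Lemma~\ref{est}, outside an event of probability $\mathbf c_1/8$, the event $\mathcal L_{W_1}$ holds and all geodesics from $V_1$ to $V_2$ lie in $B(W_1)$ and satisfy (a). On the event of Proposition~\ref{coal}, their common part contains a subpath $\sigma$ that crosses the strip $\{0\le y_1\le n\}$ and stays inside it. There are finitely many self-avoiding paths in $B(W_1)$, with distinct passage times. So (b) holds outside a further event of probability $\mathbf c_1/8$, if $\zeta$ is small. By $\mathcal L_{W_1}$ and $w,r=o(n)$,
\begin{equation}\label{sig}
\tau_{b_1}(\sigma)+\tau_{-b_1}(\sigma)=2\tau(\sigma)\ge2m(0)n-o(n).
\end{equation}

With probability tending to $1$, any two points of $B(W_1)$ on the lines $y_1=0$ and $y_1=n$ can be joined, for each sign, by a path in $B(W_1)\cap\{-n\le y_1\le2n\}$ with
\[
\tau_{\pm b_1}\le\big(m(\pm b_1)+b_1\delta/8\big)n .
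\]
To see this, move vertically to the line $y^\perp=0$ at both ends, which costs $O(w)=o(n)$. Then follow that line by steps of a large fixed length, each taken optimally within a box of a larger fixed size. The boxes fit because $w\to\infty$, and the law of large numbers applies to these finitely dependent steps.

By \eqref{kink} and \eqref{sig}, the savings over $\sigma$ for the two signs add up to at least $b_1\delta n/2$. So (c) holds for one sign. Thus $\Pp(\mathcal J^+\cup\mathcal J^-)\ge\mathbf c_1/2$.
\end{proof}

Replacing $\phi$ by $-\phi$ if necessary, we may assume that the sign is $+$, and we write $\mathcal J=\mathcal J^+$.

\subsection{Clean cells along the geodesic}
Let $x_N$ be a lattice point with first coordinate $N$ and $|x_N^\perp|\le1$. Let $\Gamma$ be a $\tau_b$-geodesic from $0$ to $x_N$ in the configuration $\omega$, chosen measurably. Let $z_j$ be its first vertex on $\{y_1=jn\}$.

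In each cell $Q$ choose a lattice point $o_Q$ on its left side. When discussing $Q$, we translate $o_Q$ to the origin. Let $\omega^Q$ be obtained from $\omega$ by replacing the weights in $\mathcal R$ by a sample from $\Pp(\cdot\mid\mathcal J)$. These samples are independent of $\omega$ and of each other. The law of $\omega^Q$ is at most $(4/\mathbf c_1)\Pp$.

Put $L=1000W_1$. Let $W_2\ge8L$ be dyadic, and put $A=\sqrt{W_2}$. Call $Q$ \emph{clean} if both $\omega$ and $\omega^Q$ satisfy:
\begin{enumerate}[(i)]
\item $\mathcal L_W$ holds for all dyadic $W\ge W_1$;
\item every forward pair in $B(2L)$ is joined by a path in $B(W_2)$ with $S\le Ar$.
\end{enumerate}
By Lemma~\ref{est}(2), in both configurations every path with ends in $B(2L)$ then has $S\ge-Ar$.

Call $Q$ \emph{usable} if it is clean and, for some $j$ with $L\le j\le N/n-L$, it contains $z_j$ and
\[
|(z_{j\pm L}-o_Q)^\perp|\le Lw/50 .
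\]

\begin{lma}\label{usable}
The constants $W_1$ and $W_2$ can be fixed so that, for small $b$ and large $N$, the expected number of usable cells is at least $N/(2n)$.
\end{lma}
\begin{proof}
We have $\tau(\Gamma)\le(1+4b)\tau(0,x_N)$. So for small $b$, with probability tending to $1$, Lemma~\ref{est}(3) applies to $\Gamma$ in the narrow frame $(n,\bar r,a)$. This has two consequences.

First, by Markov's inequality, at least $2N/(3n)$ indices $j$ in the allowed range satisfy
\[
\sum_{i=j-L}^{j+L-1}|z_{i+1}^\perp-z_i^\perp|\le8\mathbf C_1L\bar w\le Lw/100 .
\]
For these $j$, the cell containing $z_j$ is usable if it is clean.

Second, the cells of the wide frame met by $\Gamma$ lie in a connected set of at most $CN/n$ cells. Failure of $\mathcal L_W$ at a cell, in either configuration, has probability at most $Ce^{-c\sqrt W}/\mathbf c_1$ and range of dependence $CW$. Failure of (ii) has range $CW_2$. By Lemma~\ref{est}(1) and (2), its probability is at most $CL^2e^{-c\sqrt{W_2}/L}/\mathbf c_1$. By \eqref{animal}, the expected number of cells of that connected set which are not clean is at most
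\[
\frac{CN}{n}\Big(\sum_{W\ge W_1\text{ dyadic}}W^2e^{-c\sqrt W}+W_2^2Le^{-c\sqrt{W_2}/L}\Big).
\]
This is at most $N/(10n)$ if first $W_1$ and then $W_2$ is large.
\end{proof}

\subsection{Forcing the geodesic}
Let $\mathcal T_Q$ be the following event. There are paths $\sigma,\sigma'$ in $o_Q+\mathcal R$, with the same endpoints, such that (c) holds with the sign $+$ and every $\tau_b$-geodesic from $0$ to $x_N$ contains $\sigma$.

\begin{prop}\label{force}
There is $\mathbf c_2>0$, depending only on $\mu$ and $\beta$, such that in all sufficiently late selected frames, for small $b$,
\[
\Pp(\mathcal T_Q)\ge\mathbf c_2\,\Pp(Q\text{ is usable})\qquad\text{for all }Q\text{ and }N.
\]
\end{prop}
\begin{proof}
Put $s=10A$. In each of $V_1$ and $V_2$, consider the decreasing event that the region contains a path with $S\le-sr$. Apply to $\omega^Q$ the Markov kernel of the monotone coupling for these two events. This gives a configuration $\omega^*\le\omega^Q$, equal to $\omega^Q$ outside $V_1\cup V_2$, in which both regions contain such a path. By Lemma~\ref{gain}, the law of $\omega^*$ is at most $\Pp/\mathbf c_2$ for a constant $\mathbf c_2$. It suffices to show that $\omega^*\in\mathcal T_Q$ whenever $Q$ is usable.

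We write $x$ and $x'$ for the two ends of $\Gamma$, and $z_\pm=z_{j\pm L}$. Put $\mathcal R^+=B(3W_1)$. Outside $\mathcal R^+$, the perturbed weights $t_e(1+b\phi_e)$ are the same in $\omega$ and $\omega^*$. For $y\in\mathcal R^+$, both $(z_-,y)$ and $(y,z_+)$ are forward pairs in $B(2L)$. A star denotes a quantity computed in $\omega^*$. Whenever we pass between $\tau_b$ and $\tau$ below, the times involved are at most $CLn$. We take $b$ so small that the total error from doing so is less than $\zeta/2$.

\medskip\noindent\emph{The new geodesic comes nearby.} For $y\in\mathcal R^+$, cleanness and $r,w=o(n)$ give $\tau_b(z_-,y)<\tau_b(z_-,z_+)$. So $\Gamma$ avoids $\mathcal R^+$ after $z_+$. It also avoids $\mathcal R^+$ before $z_-$. Hence
\begin{equation}\label{f1}
\tau^*_b(x,x')\le\tau_b(x,z_-)+\tau_b^*(z_-,z_+)+\tau_b(z_+,x').
\end{equation}
Going through the two planted paths gives
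\begin{equation}\label{f2}
S^*(z_-,z_+)\le(3A-2s)r,
\end{equation}
whereas $S(z_-,z_+)\ge-Ar$. So $\tau_b^*(x,x')<\tau_b(x,x')$, and every $\tau_b^*$-geodesic from $x$ to $x'$ meets $\mathcal R^+$. Let $\Pi$ be the part of such a geodesic between its first vertex $y$ and its last vertex $y'$ in $\mathcal R^+$.

Since $z_-$ precedes $z_+$ on $\Gamma$, the triangle inequality gives
\begin{align*}
\tau_b(x,y)&\ge\tau_b(x,z_-)+\tau_b(z_-,z_+)-\tau_b(y,z_+)\\
&\ge\tau_b(x,z_-)+\ell(y-z_-)-2Ar-r/4 .
\end{align*}
The symmetric bound holds for $\tau_b(y',x')$. Comparing with \eqref{f1}, we obtain
\begin{equation}\label{f3}
S^*(\Pi)\le S^*(z_-,z_+)+5Ar .
\end{equation}

\medskip\noindent\emph{It visits $V_1$ and then $V_2$.} If $\Pi$ avoided $V_1\cup V_2$, it would have $S^*(\Pi)\ge-Ar$, contrary to \eqref{f2} and \eqref{f3}. Let $z$ be its first vertex in $V_1\cup V_2$. The part of $\Pi$ before $z$ has $S^*\ge-Ar$. Suppose that $z\in V_2$. Go from $z_-$ to $z$ through the planted path in $V_1$, follow $\Pi$ to $y'$, and then go to $z_+$. This gives
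\[
S^*(z_-,z_+)\le(4A-s)r+S^*(\Pi),
\]
which contradicts \eqref{f3} because $s>9A$. So $z\in V_1$. By symmetry, the last vertex of $\Pi$ in $V_1\cup V_2$ lies in $V_2$.

\medskip\noindent\emph{It contains $\sigma$.} It follows that $\Pi$ has a subpath from $V_1$ to $V_2$ with no edge in either region. This subpath is a $\tau_b^*$-geodesic, and its weights are the same in $\omega^*$ and $\omega^Q$. As $\omega^*\le\omega^Q$, its passage time in $\omega^Q$ is within $\zeta$ of the optimum. By (a), (i) and Lemma~\ref{est}(2), it stays in $B(W_1)$. By (b), it contains $\sigma$. Finally, (c) still holds in $\omega^*$, since $\sigma$ and $\sigma'$ are far from $V_1\cup V_2$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{diff}}
By Lemma~\ref{usable} and Proposition~\ref{force}, the expected number of cells $Q$ for which $\mathcal T_Q$ occurs is at least $\mathbf c_2N/(2n)$. Each region $o_Q+\mathcal R$ meets only boundedly many others. So we can keep a fixed fraction of these cells with disjoint regions. For each of them, replace $\sigma$ by $\sigma'$ in $\Gamma$. This gives
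\[
\E\tau_{b_1}(0,x_N)\le\E\tau_{b_1}(\Gamma)-\mathbf c_3b_1\delta N,
\]
where $\mathbf c_3>0$ depends only on $\mu$ and $\beta$.

The passage time of $\Gamma$ is an affine function of the parameter, and we may assume $b<b_1$. Since $\tau(\Gamma)\ge\tau(0,x_N)$,
\[
\tau_{b_1}(\Gamma)\le\tau(0,x_N)+\frac{b_1}b\big(\tau_b(0,x_N)-\tau(0,x_N)\big).
\]
Divide by $N$, let $N\to\infty$, and use concavity of $m$:
\begin{equation}\label{end}
m(b_1)\le m(0)+b_1m'(0+)-\mathbf c_3b_1\delta .
\end{equation}
The constant $\mathbf c_3$ does not depend on $b_1$. By the definition of one-sided derivatives, we may choose $b_1$ at the outset so small that \eqref{end} is false, both for $\phi$ and for $-\phi$. This contradiction shows that $\delta=0$. \qed

\subsection{Proof of Theorem~\ref{main}}
By Lemma~\ref{ae}, we may assume that $v=v_1(1,\beta)$ with $v_1>0$ and $\beta$ regular. Let $\gamma_n=Geo(0,x_n)$, and let $\phi$ be a local observable with $|\phi|\le1$. For every $b$,
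\[
b\sum_{e\in\gamma_n}t_e\phi_e\ge\tau_b(0,x_n)-\tau(0,x_n).
\]
Apply the shape theorem for all rational $b\in[-1/2,1/2]$, and let $b\to0$ from each side. By Theorem~\ref{diff}, almost surely and simultaneously for all sequences $(x_n)$,
\begin{equation}\label{lim}
\frac1n\sum_{e\in\gamma_n}t_e\phi_e\to v_1m'(0).
\end{equation}
By scaling, such a deterministic limit exists for every local observable $\phi$.

Let $0<\epsilon<1/2$. By a Peierls bound there is $\eta>0$ with the following property. Almost surely, on every sufficiently long self-avoiding path from $0$, at most a fraction $\epsilon$ of the edges have $t_e<\eta$. Using this for one fixed $\epsilon$ shows that $\#\gamma_n\le Cn$ for large $n$.

Given a local observable $f$, apply \eqref{lim} with $\phi_e=f_e\mathbf 1_{\{t_e\ge\eta\}}/t_e$. All limit points of $n^{-1}\sum_{e\in\gamma_n}f_e$ then lie within $C\epsilon\sup|f|$ of a deterministic number. Letting $\epsilon\to0$ shows that this sequence has a deterministic limit. For $f=1$ the limit is $\lambda$, which is positive because $\#\gamma_n\ge\|x_n\|_1$. Dividing by it gives $\langle f\rangle$. \qed

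\end{document}
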